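\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Uniqueness in law for equations driven by fractional Brownian motion with $H>1/2$, by non-linear regressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
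We study the equation $dX_t=b(t,X_t)\,dt+\sigma(X_t)\,dB^H_t$, where $B^H$ is a fractional Brownian motion with a non-integer Hurst index $H\in(1/2,\infty)$. We show that a weak solution exists and is unique in law if $\sigma$ is uniformly elliptic and H\"older continuous of order $\zeta>|1-1/H|$, and $b\in L^q_tC^\eta_x$ with $\eta\geq0$ and $\eta>1-1/(Hq')$. The threshold for the drift is the one predicted by scaling, and it is sharp. For $H<1$ the result covers bounded Borel drifts and the whole \emph{Young range} $\zeta>1/H-1$. For additive noise and $H\in(1/2,1)$ we also treat time-dependent distributional drifts of regularity $\eta>1/2-1/(2H)$. The proofs extract from $B^H$ a multi-scale family of independent local \emph{innovations}, and approximate the solution by a non-linear regression on one innovation at a time.
\end{abstract}

\section{Introduction}

Fractional Brownian motion with Hurst index $H>1/2$ is the basic model of a noise with long memory. Its iterated integrals, which correspond to $H>1$, appear when a noise acts on a system through the velocity or the acceleration. Consider the equation
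\be\label{SDE}
X_t=x+\int_0^tb(s,X_s)\,ds+\int_0^t\sigma(X_s)\,dB^H_s
\ee
in $\R^d$, with $b$ and $\sigma$ H\"older continuous in space of orders $\eta$ and $\zeta$. A non-degenerate noise can restore uniqueness for such an equation, and \emph{pathwise} uniqueness is well studied. It holds for additive noise when $\eta>1-1/(2H)$ \cite{CG,Ge,GG}, and for $b=0$, $H<1$ and elliptic $\sigma$ when $\zeta>1/(2H)$ \cite{MM}.

For diffusions, uniqueness \emph{in law} needs much less regularity than pathwise uniqueness, and scaling suggests the same for \eqref{SDE}. However, the usual tools are missing. The solution is not Markov, so there is no Kolmogorov equation in $\R^d$. For $H>1/2$ the integral of a bounded function need not belong to the Cameron--Martin space, so Girsanov's theorem does not remove even a bounded drift. This leaves two natural questions:
\begin{itemize}
\item[(I)] is the law of the solution unique for every H\"older drift which is sub-critical under scaling, that is, for $\eta>1-1/H$?
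\item[(II)] for $H<1$ and elliptic $\sigma$, is the law unique as soon as the equation makes sense as a Young equation, that is, for $\zeta>1/H-1$?
\end{itemize}
The gap in (I) between the scaling threshold and the known results is discussed in \cite{GG}. Weak uniqueness below the pathwise threshold was obtained in \cite{BM} for $H\leq1/2$ and autonomous drifts. Its extension to $H\in(1/2,1)$ and time-dependent drifts is posed as an open problem in \cite[Section~1.4]{HR}.

In this paper we answer (I) and (II) affirmatively, and we solve the problem from \cite{HR}. Section \ref{s34} contains a comparison with earlier work.

The main idea comes from Kulik's study \cite{K} of locally $\alpha$-stable L\'evy-type processes. There the process is approximated in law by a \emph{non-linear regression} $\mathfrak f_t(x)+t^{1/\alpha}U$, in which the regressor $\mathfrak f_t$ is a flow and $U$ is a stable innovation. Under the \emph{balance condition} $\alpha+\eta>1$ the error is of relative order $t^\delta$, although the drift may be much larger than the noise. The errors are then summed in the operator norm on bounded functions, and no kernel estimates are needed. We follow this scheme with $1/H$ in place of $\alpha$.

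The new difficulty is the memory: a perturbation of $B^H$ on a short interval changes the conditional law of its whole future. We remove it by writing
\be\label{split}
B^H=R+\sum_{I}S_I\,\xi_I .
\ee
Here $I$ runs over dyadic intervals, $S_I$ is a smooth step of height $\asymp|I|^H$ which rises inside $I$, the $\xi_I$ are independent Gaussian vectors, and $R$ is independent of them. Once $I$ has ended, $\xi_I$ affects the future only through the current position of the solution. Over an interval of length $\ell\asymp|I|$ we get the regression
\be\label{regr}
X_{t+\ell}\approx\mathfrak f+c\,|I|^H\sigma(X_t)\,\xi_I,
\ee
where $\mathfrak f$ is the flow of \eqref{SDE} with the single step $S_I\xi_I$ deleted. The error in \eqref{regr} is of order $\ell^{H+\delta}$. This yields a Lipschitz bound for the averaged flow which is stable under approximation of the coefficients, and uniqueness follows.

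The paper is organized as follows. Section \ref{s2} fixes the notation and the notion of a solution. Section \ref{s3} states and discusses the results. In Section \ref{s4} we construct \eqref{split} and prove \eqref{regr}. Theorems \ref{t1}--\ref{t3} are proved in Sections \ref{s5}--\ref{s7}. Three auxiliary estimates are collected in the Appendix.

\section{Notation and preliminaries}\label{s2}

For $H\in(0,1)$, $B^H_t$, $t\in\R$, is a two-sided fractional Brownian motion in $\R^m$ with independent components. For a non-integer $H>1$ we put $B^H_t=\int_0^tB^{H-1}_s\,ds$. We fix a non-integer $H>1/2$, and write $B=B^H$ and $\mathcal B_t=\sigma(B_s,\,s\leq t)$. By self-similarity it suffices to study \eqref{SDE} on $[0,1]$. The initial point $x\in\R^d$ is fixed.

\begin{dfn}
A continuous process $X$, defined on the same probability space as $B$, is \emph{non-anticipating} if for each $t\in[0,1]$ the $\sigma$-fields $\sigma(X_s,\,s\leq t)$ and $\sigma(B)$ are conditionally independent given $\mathcal B_t$. A \emph{weak solution} to \eqref{SDE} is a pair $(X,B)$ such that $X$ is non-anticipating and \eqref{SDE} holds a.s. For $H<1$ we require that $X$ has finite $p$-variation for every $p>1/H$, and the last integral in \eqref{SDE} is a Young integral. For $H>1$ it is a Lebesgue--Stieltjes integral.
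\end{dfn}

Non-anticipation is the compatibility condition of \cite{Ku}. It holds under the customary definition, where $X$ is adapted to a filtration with respect to which the Wiener process generating $B$ is a Wiener process. If $B$ is given only for $t\geq0$, one adds its past conditionally independently of $X$ given $(B_t)_{t\geq0}$. Thus our uniqueness statements cover both the one-sided and the two-sided conventions.

We write $|w|_{p;[s,t]}$ for the $p$-variation of a path $w$, and $q'$ for the exponent conjugate to $q$. By $\|\cdot\|_a$, $a\in\R$, we denote the norm of the H\"older--Besov space $\mathcal C^a=B^a_{\infty,\infty}(\R^d)$. We fix a smooth probability density $\rho$ supported in the unit ball of $\R^d$, and put $\rho_r=r^{-d}\rho(\cdot/r)$.

\section{The main results}\label{s3}

\subsection{Conditions}

\begin{itemize}
\item[$\mathbf H^{drift}$.] The function $b:[0,1]\times\R^d\to\R^d$ is Borel. For some $\eta\in[0,1]$, $q\in(1,\infty]$ and $\beta\in L^q(0,1)$,
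$$
|b(t,x)|\leq\beta(t),\qquad|b(t,x)-b(t,y)|\leq\beta(t)|x-y|^\eta,
$$
and the \emph{balance condition} holds:
\be\label{balance}
\eta>1-\frac1{Hq'}.
\ee
\item[$\mathbf H^{\sigma}$.] The function $\sigma:\R^d\to\R^{d\times m}$ is bounded, $\sigma\sigma^*\geq c\,\mathrm{Id}$ for some $c>0$, and $\sigma$ is H\"older continuous of some order $\zeta\leq1$ with
\be\label{zeta}
\zeta>\Big|1-\frac1H\Big|.
\ee
\end{itemize}

\begin{rem}
For $\eta=0$ no continuity of $b$ is required, and \eqref{balance} reads $H<1/q'$. For $H<1$, \eqref{zeta} is Young's condition $H(1+\zeta)>1$. For $H>1$ the term $\sigma(X)\dot B$ acts also as a bounded drift, and \eqref{zeta} is the balance condition for it.
\end{rem}

\subsection{The main statements}

Our first result answers questions (I) and (II).

\begin{thm}\label{t1}
Let $H\in(1/2,\infty)\setminus\mathbb N$, and let $\mathbf H^{drift}$ and $\mathbf H^\sigma$ hold. Then \eqref{SDE} has a weak solution, and all weak solutions have the same joint law of $(X,B)$.
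\end{thm}

In particular, for $H\in(1/2,1)$ the equation is weakly well posed for every bounded Borel $b$ and every bounded, uniformly elliptic $\sigma$ which is H\"older continuous of order greater than $1/H-1$.

For $H<1$ and $q=\infty$ the threshold in \eqref{balance} is negative, which suggests that the drift may be a distribution. Let $m=d$, $\sigma=\mathrm{Id}$, and let $t\mapsto b_t$ be a bounded, weakly measurable family in $\mathcal C^\eta$ with $\eta<0$. Let $b^n_t$ be the convolution of $b_t$ with the centered Gaussian density of covariance $n^{-1}\mathrm{Id}$. For a process $\psi$ put
$$
[\psi]=\sup_{s<t}\frac{\|\psi_t-\psi_s\|_{L^2(\Omega)}}{(t-s)^{\kappa}},\qquad\kappa=\frac{1+H}2.
$$
Following \cite{BM}, we call $(X,B)$ a \emph{regularized solution} if $X=x+\psi+B$ is non-anticipating, $[\psi]<\infty$, and $\int_0^tb^n_s(X_s)\,ds\to\psi_t$ in probability for every $t$.

\begin{thm}\label{t2}
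Let $H\in(1/2,1)$ and $\frac12-\frac1{2H}<\eta<0$. Then a regularized solution exists, and all regularized solutions have the same joint law of $(X,B)$.
\end{thm}

The last statement shows that the threshold in \eqref{balance} cannot be lowered. It is a version of the Peano-type examples from \cite{CdR,GG}, and we include it for completeness.

\begin{thm}\label{t3}
Let $q\in(1,\infty]$ and $0<\eta<1-1/(Hq')$. For $d=m=1$, $\sigma=1$, $x=0$ there is a drift which satisfies $\mathbf H^{drift}$ except for \eqref{balance}, and for which \eqref{SDE} has two weak solutions with different laws.
\end{thm}

If one solution has the form $X=G(B)$, then uniqueness of the joint law forces every solution to equal $G(B)$. This gives the following.

\begin{cor}\label{cor}
Under the conditions of Theorem \ref{t1} or Theorem \ref{t2}, if two different solutions can be built on the same noise, then no solution is a function of the noise.
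\end{cor}

\subsection{Possible extensions}

The proofs of Theorems \ref{t1} and \ref{t2} use three properties of $B$: it is Gaussian, its paths have the usual H\"older regularity, and its Cameron--Martin norm satisfies \eqref{CM} below. Hence they apply without change to the Riemann--Liouville process.

We do not treat the case of equality in \eqref{balance} or \eqref{zeta}, nor drifts in Theorem \ref{t2} which are unbounded in time. We do not claim that \eqref{zeta}, or the threshold in Theorem \ref{t2}, is necessary for uniqueness. The restriction $H>1/2$ is essential for our method, because otherwise the series \eqref{split} diverges.

\subsection{Some related results}\label{s34}

\emph{1. Strong solutions for additive noise.} The theory starts with \cite{NO,CG}, and was extended to $H>1$ in \cite{Ge}. For $q\leq2$, strong well-posedness under \eqref{balance} is proved in \cite{GG}. For $q>2$ that result requires $\eta>1-1/(2H)$, and the examples of \cite{HR} show that pathwise uniqueness can fail below this threshold. Thus the additive case of Theorem \ref{t1} is new for $q>2$. Corollary \ref{cor} gives the conclusion anticipated in \cite[Section~1.4]{HR}. For recent strong results with integrable drifts see \cite{BLM}.

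\emph{2. Weak solutions for additive noise.} Weak existence for $H<1$ and $\eta>1/2-1/(2H)$ is known from \cite{GG}, so the new part of Theorem \ref{t2} is uniqueness. In \cite{BM} uniqueness is proved in this range for $H\leq1/2$ and autonomous drifts, by generalized couplings. For $H=3/2,5/2,\dots$ the equation is a component of a degenerate Markov diffusion, and the threshold $1-1/H$ follows from \cite{CdR,CM}. We know of no earlier result which reaches this threshold for other $H>1$.

\emph{3. Multiplicative noise.} For $H<1$ the pathwise theory \cite{Ly,FV} gives uniqueness when $\sigma$ has regularity above $1/H$. For elliptic $\sigma$ this was lowered to $1/(2H)$ in \cite{MM}. Drifts with $\eta>1-1/(2H)$ and smooth $\sigma$ are treated in \cite{DG}. To our knowledge, in dimension $d\geq2$ uniqueness of any kind was open for $1/H-1<\zeta\leq1/(2H)$.

\emph{4. Methods.} Besides \cite{K}, we use several known devices. Splitting off a regular part of a noise and conditioning on the rest is common for Markov chains; see \cite{BR}. The bound \eqref{CM} is an atomic estimate in the sense of \cite{FJ}. Section \ref{s51} follows the Campanato--Safonov approach to Schauder estimates. Lemmas \ref{lK}(a) and \ref{lD} use the one-step method of \cite{DF}, and Lemma \ref{lK}(b) is an instance of stochastic sewing \cite{Le}.

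\section{Preliminaries to the proofs: innovations and the regression formula}\label{s4}

We first fix the exponents. Since the coefficients are bounded in space, we may assume that $\eta<1$ and $\zeta<1$. For $h<H$ put
$$
\bar h=h\wedge1,\qquad p=1/\bar h,\qquad\theta=\bar h\wedge(1/q'),\qquad\eps=(H-h)/2.
$$
By \eqref{balance} and \eqref{zeta} we can choose $h\in(1/2,H)$, with $h>1$ if $H>1$, such that $\bar h(1+\zeta)>1$ and
\be\label{delta}
\delta:=\min\{h+\zeta\theta,\ 1/q'+h\eta,\ 1+h\zeta\}-H>0.
\ee
In the setting of Theorem \ref{t2} any $h\in(1/2,H)$ will do. Denote by $\|w\|_{[s,t]}$ the H\"older seminorm of order $\bar h$ on $[s,t]$, and put $\|w\|=\|w\|_{[0,1]}$. Then $\|B\|<\infty$ a.s.

Constants $C$ may depend on the dimensions, the exponents, $\|\beta\|_{L^q}$, the constants in $\mathbf H^\sigma$ (or $\sup_t\|b_t\|_\eta$ in Section \ref{s6}), and the truncation level $L$ introduced below. They never depend on the grid level $j$, or on the smoothness of approximating coefficients.

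\subsection{Splitting of the noise}

Let $\mathcal I$ be the family of dyadic intervals $I=[l_I,l_I+|I|]\subset[0,1]$. Every subinterval of $[0,1]$ of length $\ell$ contains some $I\in\mathcal I$ with $|I|\geq\ell/4$. Fix a smooth non-decreasing function $S$ such that $S'$ has compact support in $(0,1)$, $S(0)=0$ and $S(1)=1$. Put
$$
S_I(t)=c_H|I|^HS\Big(\frac{t-l_I}{|I|}\Big).
$$
Let $\mathcal H$ be the Cameron--Martin space of one component of $B$. We show in Appendix \ref{sA1} that for a suitable $c_H>0$ and all finite sums
\be\label{CM}
\Big\|\sum_Iu_IS_I\Big\|_{\mathcal H}^2\leq\sum_Iu_I^2.
\ee

\begin{lem}\label{lS}
Let $X$ be non-anticipating. On an extension of the probability space there are independent standard Gaussian vectors $\xi_I\in\R^m$, $I\in\mathcal I$, and a continuous process $R$ independent of them, such that \eqref{split} holds and the law of $(R,\xi)$ does not depend on $X$. Moreover:
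\begin{itemize}
\item[(a)] for each $t$, the family $(\xi_I)_{l_I\geq t}$ is independent of $\sigma(R;\ \xi_I,\,l_I<t;\ X_s,\,s\leq t)$;
\item[(b)] for each $\lambda>0$,
$\ \sup_{\mathcal J\subset\mathcal I}\E\exp\big(\lambda\|\sum_{I\in\mathcal J}S_I\xi_I\|^p\big)<\infty$.
\end{itemize}
\end{lem}

\begin{proof}
We work componentwise. Let $B(g)$ be the Wiener integral of $g\in\mathcal H$, so that $\E B(g)B_t=g(t)$. By \eqref{CM} the matrix $1_{I=J}-\langle S_I,S_J\rangle_{\mathcal H}$ is non-negative definite. Take a centered Gaussian family $\xi'$ with this covariance, independent of $(X,B)$, and put
$$
\xi_I=B(S_I)+\xi'_I.
$$
The $\xi_I$ are independent and standard, and $\E B_t\xi_I=S_I(t)$. Hence for every $\mathcal J\subset\mathcal I$
$$
\sum_{I\in\mathcal J}S_I\xi_I=\E[B\,|\,\xi_I,\,I\in\mathcal J],
$$
and the series converges uniformly a.s.\ by martingale convergence in $C[0,1]$. The process $R=B-\E[B\,|\,\xi]$ is independent of $\xi$. Since $1\leq p<2$, Jensen's inequality and Fernique's theorem give (b). In particular $\|R\|<\infty$ a.s.

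If $l_I\geq t$, then $S_I$ vanishes on $(-\infty,t]$. Therefore $\mathcal B_t\subset\mathcal N_t:=\sigma(R;\,\xi_I,\,l_I<t)$. Take bounded variables $\Xi$, $G$, $F$, measurable with respect to $\sigma(X_s,s\leq t)$, $\mathcal N_t$ and $\sigma(\xi_I,l_I\geq t)$ respectively. The variables $G,F$ are functions of $(B,\xi')$, and $\E[\Xi\,|\,B,\xi']=\E[\Xi\,|\,\mathcal B_t]$ is $\mathcal N_t$-measurable. Thus
$$
\E[\Xi GF]=\E\big[\E[\Xi\,|\,\mathcal B_t]\,GF\big]=\E[\Xi G]\,\E F,
$$
which proves (a).
\end{proof}

\subsection{Truncation, and reduction to a short interval}\label{s42}

Let $\chi:\R^m\to[0,1]$ be smooth, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$. Put
$$
\chi_L=1_{\|R\|\leq L}\prod_{I\in\mathcal I}\chi\big(|I|^\eps\xi_I/L\big),\qquad d\P^L=\frac{\chi_L}{\E\chi_L}\,d\P,\qquad\P^\infty=\P.
$$
By the Borel--Cantelli lemma $\sup_I|I|^\eps|\xi_I|<\infty$ a.s. Hence $\P^L\to\P$ in total variation as $L\to\infty$. We consider only $L\geq1$ with $\E\chi_L\geq1/2$. Under $\P^L$ the $\xi_I$ are independent, $|\xi_I|\leq2L|I|^{-\eps}$, and their densities $p_I$ satisfy
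\be\label{pI}
\|\nabla p_I\|_{L^1}\leq C.
\ee

Fix a \emph{grid level} $j\geq0$, and call the dyadic intervals of length $2^{-j}$ \emph{cells}. An innovation $\xi_I$ is \emph{coarse} if $|I|>2^{-j}$. It is \emph{free at $t$} if it is not coarse and $l_I\geq t$. Let $\G_t$ be generated by $R$, by $(X_s)_{s\leq t}$, and by the innovations which are not free at $t$.

The density $\chi_L$ is a product, so Lemma \ref{lS}(a) gives the following property for every $L\leq\infty$:
\be\label{free}
\text{under $\P^L$, the innovations free at $t$ are independent of each other and of $\G_t$.}
\ee
Let $\E_t$ be the operator which integrates out the innovations free at $t$ in a functional of $(R,\xi)$, using their $\P^L$-law. If $G(z)$ is such a functional with a parameter $z$, and $\Xi$ is $\G_t$-measurable, then by \eqref{free}
\be\label{subst}
\E^L[G(\Xi)\,|\,\G_t]=(\E_tG)(\Xi).
\ee

\begin{lem}\label{lM}
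Let $L<\infty$, let $[t_0,t_1]$ be a cell, and let $t\in[t_0,t_1]$. Then for each $\lambda>0$, $\P^L$-a.s.,
$$
\E_t\exp\big(\lambda\|B\|_{[t,t_1]}^p\big)\leq C_\lambda .
$$
\end{lem}

\begin{proof}
Among the steps which are not free at $t$, at most one of each length is non-constant on $[t,t_1]$. Each of them satisfies $\|S_I\xi_I\|\leq C|I|^{H-\bar h-\eps}\leq C|I|^\eps$. Together with $R$ they therefore contribute at most $C$ to $\|B\|_{[t,t_1]}$. The $\P^L$-law of the free innovations has a density at most $2$ with respect to their Gaussian law. It remains to apply Lemma \ref{lS}(b).
\end{proof}

The next lemma reduces uniqueness to an approximation on one cell.

\begin{lem}\label{lR}
Fix $L\leq\infty$ and two non-anticipating processes started at $x$, each extended as in Lemma \ref{lS}. Assume the following for all large $j$. For every cell $[t_0,t_1]$, every $f\in C_b^\infty(\R^d)$ and every $\epsilon>0$, there is a bounded measurable function $U(z)$ of $z$, $R$ and the coarse innovations, such that for both processes
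\be\label{approx}
\E^L\Big|\E^L[f(X_{t_1})\,|\,\G_{t_0}]-U(X_{t_0})\Big|\leq\epsilon.
\ee
Then the two laws of $(X,B)$ under $\P^L$ coincide.
\end{lem}

\begin{proof}
Fix a large $j$. We show by induction on $k$ that the joint law of $R$, the coarse innovations and $(X_{i2^{-j}})_{i\leq k}$ is the same for both processes. This is clear for $k=0$.

Assume it for $k$, and put $t_0=k2^{-j}$. Let $\Xi$ be a function of the listed variables with $|\Xi|\leq1$. By \eqref{approx}, $\E^L[\Xi f(X_{t_1})]$ is within $\epsilon$ of $\E^L[\Xi U(X_{t_0})]$, and the latter is the same for both processes. Since $\epsilon$ and $f$ are arbitrary, the claim holds for $k+1$.

Letting $j\to\infty$ and using the continuity of $X$, we see that the laws of $(R,\xi,X)$ coincide.
\end{proof}

\subsection{The regression formula}

In this subsection everything is deterministic. Let $b,\sigma$ satisfy $\mathbf H^{drift}$ and $\mathbf H^\sigma$. Consider a solution $Y$ of finite $p$-variation to \eqref{SDE} on $[t,s]$, with $B$ replaced by a path $w$. Put $\ell=s-t$ and $\beta_{t,s}=\int_t^s\beta(r)\,dr\leq C\ell^{1/q'}$. If $K\geq1$ and $\|w\|_{[t,s]}\leq K$, then
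\begin{align}
|Y|_{p;[t,s]}&\leq CK^C(\ell^{\bar h}+\beta_{t,s})\leq CK^C\ell^\theta,\label{var}\\
\sup_{r\in[t,s]}\Big|\int_t^r\big(\sigma(Y_u)-\sigma(Y_t)\big)\,dw_u\Big|&\leq CK\ell^{\bar h}\,|Y|_{p;[t,s]}^\zeta;\label{young}
\end{align}
see Appendix \ref{sA2}.

\begin{lem}\label{lG}
Let $I\subset[t,s]$ and $|\xi|\leq2L|I|^{-\eps}$, where $L<\infty$. Let $w$ and $w+S_I\xi$ have seminorms at most $K$ on $[t,s]$, where $K\geq1$. Let $Y$ be a solution driven by $w$ with $Y_t=z_0$, and let $X$ be a solution driven by $w+S_I\xi$ with $X_t=z$. If $|z-z_0|\leq\ell^H$, then
\be\label{regression}
\Big|X_s-Y_s-(z-z_0)-c_H|I|^H\sigma(z_0)\,\xi\Big|\leq CK^C\ell^{H+\delta}.
\ee
\end{lem}

\begin{proof}
For $r\in[t,s]$ we write
$$
X_r-Y_r=z-z_0+\sigma(z_0)S_I(r)\xi+J^1_r+J^2_r+J^3_r,
$$
where
\begin{gather*}
J^1_r=\int_t^r\big(\sigma(X_u)-\sigma(z_0)\big)\xi\,dS_I(u),\qquad
J^2_r=\int_t^r\big(b(u,X_u)-b(u,Y_u)\big)\,du,\\
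J^3_r=\int_t^r\big(\sigma(X_u)-\sigma(Y_u)\big)\,dw_u.
\end{gather*}
Put $D=\sup_{[t,s]}|X-Y|$. The total variation of $S_I\xi$ is at most $C\ell^h$, and $|X_u-z_0|\leq CK^C\ell^\theta$ by \eqref{var}. Hence
$$
|J^1|\leq CK^C\ell^{h+\zeta\theta},\qquad|J^2|\leq C\ell^{1/q'}D^\eta.
$$
If $H<1$, we apply \eqref{var} and \eqref{young} to $X$ and to $Y$, and use $|\sigma(z)-\sigma(z_0)|\leq C\ell^{H\zeta}$. (The bound \eqref{young} holds for any path of finite $p$-variation in place of $Y$.) If $H>1$, then $w$ is Lipschitz. This gives
$$
|J^3|\leq CK^C\ell^{h+\zeta\theta}\quad(H<1),\qquad|J^3|\leq CK\ell D^\zeta\quad(H>1).
$$
Consequently
$$
D\leq CK^C\ell^h+C\ell^{1/q'}D^\eta+1_{H>1}\,CK\ell D^\zeta.
$$
Since $\eta,\zeta<1$, this implies
$$
D\leq CK^C\Big(\ell^h+\ell^{1/(q'(1-\eta))}+1_{H>1}\,\ell^{1/(1-\zeta)}\Big)\leq CK^C\ell^h,
$$
where the last inequality is due to \eqref{balance} and \eqref{zeta}. Substituting this bound into the estimates for $J^2,J^3$ and recalling \eqref{delta}, we obtain \eqref{regression}.
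\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s5}

We call a pair $(\wt b,\wt\sigma)$ \emph{regular} if
$$
\wt b(t,\cdot)=b^n(t,\cdot):=1_{\beta(t)\leq n}\,b(t,\cdot)*\rho_{1/n},\qquad\wt\sigma=\sigma^k:=\sigma*\rho_{1/k},
$$
with $k$ so large that $\sigma^k(\sigma^k)^*\geq(c/2)\,\mathrm{Id}$. Regular pairs satisfy $\mathbf H^{drift}$ and $\mathbf H^\sigma$ with the same $\beta$ and with common constants.

For a regular pair the equation is pathwise well posed. Its solution $\wt X^{t,z}$, started from $z$ at time $t$, has the flow property, and
\be\label{flow}
|\wt X^{t,z}_s-\wt X^{t,z'}_s|\leq\wt C\exp\big(\wt C\|B\|_{[t,s]}^p\big)\,|z-z'|,
\ee
where $\wt C$ depends on $n$ and $k$; see Appendix \ref{sA2}.

In Sections \ref{s51} and \ref{s52} we fix $L<\infty$, a cell $[t_0,t_1]$ and $f\in C_b^\infty$, and we work under $\P^L$.

\subsection{The averaged flow: a uniform Lipschitz bound}\label{s51}

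For a regular pair and $t\in[t_0,t_1]$ define the random function
$$
U_t(z)=\E_tf\big(\wt X^{t,z}_{t_1}\big).
$$
It depends on $B$ only through the increments on $[t,t_1]$. Hence
\be\label{nomemory}
\text{$U_s$ does not depend on $\xi_I$ if $I\subset[t_0,s]$.}
\ee
For the same reason $U_{t_0}(z)$ is a function of $z$, $R$ and the coarse innovations. The variable $\wt X^{t,z}_s$ does not depend on the innovations free at $s$, so the flow property gives
\be\label{dpp}
U_t(z)=\E_tU_s\big(\wt X^{t,z}_s\big),\qquad t_0\leq t\leq s\leq t_1.
\ee

\begin{prop}\label{pL}
There is $j_*$ such that for all $j\geq j_*$, all regular pairs and all $t\in[t_0,t_1]$,
$$
\Lip(U_t)\leq2\,\Lip(f)\quad\text{a.s.}
$$
\end{prop}

\begin{proof}
Put $\Lambda=\sup_t\operatorname{ess\,sup}\Lip(U_t)$. By \eqref{flow} and Lemma \ref{lM}, $\Lambda<\infty$. Fix $t<t_1$ and $z_0\in\R^d$, and put $\ell_0=t_1-t$.

\emph{Step 1: approximation at one scale.} For $\ell\leq\ell_0$ put $s=t+\ell$, and choose $I\subset[t,s]$ with $|I|\geq\ell/4$. Then $\xi_I$ is free at $t$. Let $Y$ solve the regular equation driven by $B-S_I\xi_I$, with $Y_t=z_0$. Define
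$$
V_\ell(z)=\E_tU_s\Big(Y_s+z-z_0+c_H|I|^H\wt\sigma(z_0)\,\xi_I\Big).
$$
We use \eqref{dpp}, Lemma \ref{lG} with $K=C+\|B\|_{[t,t_1]}$, and Lemma \ref{lM}, and get
\be\label{UV}
|U_t(z)-V_\ell(z)|\leq C\Lambda\ell^{H+\delta},\qquad|z-z_0|\leq\ell^H.
\ee

\emph{Step 2: smoothness of the approximation.} Neither $Y_s$ nor, by \eqref{nomemory}, $U_s$ depends on $\xi_I$. The matrix $\wt\sigma(z_0)$ has a right inverse of norm at most $C$. Thus a shift of $z$ by $y$ can be replaced by a shift of $\xi_I$ by a vector of length at most $C|y|\ell^{-H}$. By \eqref{pI}, such a shift changes $p_I$ by at most $C|y|\ell^{-H}$ in $L^1$. We apply this to the function $U_s(\cdot+y)-U_s(\cdot)$, which is bounded by $\Lambda|y|$, and obtain
\be\label{V2}
|V_\ell(z_0+2y)-2V_\ell(z_0+y)+V_\ell(z_0)|\leq C\Lambda|y|^2\ell^{-H}.
\ee
For $\ell=\ell_0$ we have $U_s=f$, and so
\be\label{V1}
\Lip(V_{\ell_0})\leq\Lip(f).
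\ee

\emph{Step 3: summation over scales.} Fix a unit vector $e$. For $i\geq0$ put
$$
r_i=2^{-i}\ell_0^{H+\delta/2},\qquad\ell_i=r_i^{1/(H+\delta/2)},\qquad Q_i=\frac{U_t(z_0+r_ie)-U_t(z_0)}{r_i}.
$$
Note that $r_i\leq\ell_i^H$. By \eqref{UV} and \eqref{V1},
$$
|Q_0|\leq\Lip(f)+C\Lambda\ell_0^{\delta/2}.
$$
The quantity $r_i(Q_i-Q_{i+1})$ is the second difference of $U_t$ at $z_0$ with step $r_{i+1}e$. Therefore \eqref{UV} and \eqref{V2} with $\ell=\ell_i$ give
$$
|Q_i-Q_{i+1}|\leq C\Lambda\Big(\frac{\ell_i^{H+\delta}}{r_i}+\frac{r_i}{\ell_i^{H}}\Big)=2C\Lambda\ell_i^{\delta/2}.
$$
The $\ell_i$ decrease geometrically and $\ell_0\leq2^{-j}$. Hence
$$
\sup_i|Q_i|\leq\Lip(f)+C\Lambda2^{-j\delta/2}.
$$
Only the countably many times $t+\ell_i$ were used, so a.s.\ this holds for all $z_0$ and $e$ simultaneously. It bounds $|\nabla U_t|$ at every point of differentiability. By Rademacher's theorem,
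$$
\Lambda\leq\Lip(f)+C\Lambda2^{-j\delta/2}.
$$
We choose $j_*$ with $C2^{-j_*\delta/2}\leq1/2$.
\end{proof}

\subsection{Uniqueness}\label{s52}

Let $j\geq j_*$, and let $(X,B)$ be any weak solution. Divide the cell by points $\tau_i$ into intervals of equal length $\ell$. Let $\wt X^i$ solve the regular equation from $X_{\tau_i}$ at time $\tau_i$. By \eqref{subst} and \eqref{dpp},
$$
\E^L\big[U_{\tau_{i+1}}(\wt X^i_{\tau_{i+1}})\,\big|\,\G_{\tau_i}\big]=U_{\tau_i}(X_{\tau_i}).
$$
Since $U_{t_1}=f$, telescoping and Proposition \ref{pL} give
\be\label{tele}
\E^L\Big|\E^L[f(X_{t_1})\,|\,\G_{t_0}]-U_{t_0}(X_{t_0})\Big|\leq2\,\Lip(f)\sum_i\E^L\big|X_{\tau_{i+1}}-\wt X^i_{\tau_{i+1}}\big|.
\ee

Put $K=1+\|B\|$. By \eqref{var}, the $p$-variations of $X$ and $\wt X^i$ on $[\tau_i,\tau_{i+1}]$ are at most $v_i=CK^C(\ell^{\bar h}+\beta_{\tau_i,\tau_{i+1}})$. Let $A_n$ be the spatial Lipschitz constant of $b^n$. We freeze $\sigma$ and $\sigma^k$ at $X_{\tau_i}$ and use \eqref{young}:
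$$
\big|X_{\tau_{i+1}}-\wt X^i_{\tau_{i+1}}\big|\leq\int_{\tau_i}^{\tau_{i+1}}|b-b^n|(r,X_r)\,dr+2A_n\ell v_i+K\ell^{\bar h}\big(\|\sigma-\sigma^k\|_\infty+Cv_i^\zeta\big).
$$
There are at most $1/\ell$ terms, and $\sum_i\beta_{\tau_i,\tau_{i+1}}^\zeta\leq C\ell^{\zeta-1}$ by H\"older's inequality. All moments of $K$ are finite. Hence the sum in \eqref{tele} is at most
\be\label{total}
\E^L\int_0^1|b-b^n|(r,X_r)\,dr+CA_n\ell^{\bar h}+C\ell^{\bar h(1+\zeta)-1}+C\ell^{\bar h-1}\|\sigma-\sigma^k\|_\infty.
\ee

The first term tends to $0$ as $n\to\infty$, by dominated convergence. Indeed, if $\eta>0$, then $b^n(r,\cdot)\to b(r,\cdot)$ everywhere for a.a.\ $r$. If $\eta=0$, the convergence holds almost everywhere, and $X_r$ has a density by Lemma \ref{lD}.

Now take two weak solutions. We can make \eqref{total} arbitrarily small for both of them by choosing first $n$, then $\ell$, and then $k$. Thus \eqref{approx} holds with $U=U_{t_0}$. By Lemma \ref{lR}, the laws of $(X,B)$ under $\P^L$ coincide. Letting $L\to\infty$ completes the proof of uniqueness.

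\subsection{Existence}\label{s53}

Let $X^n$ solve the equation with coefficients $(b^n,\sigma^n)$. It is adapted to $(\mathcal B_t)$, hence non-anticipating. By \eqref{var} the pairs $(X^n,B)$ are tight. Let $(X,B)$ be a limit in law along a subsequence.

The process $X$ is non-anticipating. Indeed, this property says that
$$
\E\Big[G_1\big((X_s)_{s\leq t}\big)\,G_2(B)\,\big(G_3(B)-\E[G_3(B)\,|\,\mathcal B_t]\big)\Big]=0
$$
for bounded continuous $G_1$, bounded $\mathcal B_t$-measurable $G_2$, and bounded $G_3$. The law of $B$ does not depend on $n$, so the factor depending on $B$ can be approximated in $L^1$ by continuous functions, uniformly in $n$. The identity therefore passes to the limit.

The bound \eqref{var} holds for every $h$ close to $H$, and it passes to the limit as well. Young integrals are continuous under uniform convergence with bounded variation norms \cite[Chapter~6]{FV}, so the integrals $\int\sigma^n(X^n)\,dB$ converge jointly with $(X^n,B)$ to $\int\sigma(X)\,dB$. If $\eta>0$, the drift terms converge by dominated convergence.

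Let $\eta=0$. By Lemma \ref{lD}, for $s\geq r^{1/(H+\delta/2)}$,
$$
\E|b^n-b^k|(s,X^n_s)\leq Cr^{\delta'}\beta(s)+\E\big(|b^n-b^k|(s,\cdot)*\rho_r\big)(X^n_s).
$$
For fixed $r$ and a.a.\ $s$, the convolution is bounded by $2\beta(s)$ and tends to $0$ locally uniformly as $n,k\to\infty$. Using tightness and then letting $r\to0$, we get
$$
\E\int_0^1|b^n-b^k|(s,X^n_s)\,ds\to0,\qquad n,k\to\infty.
$$
The bound of Lemma \ref{lD} is preserved under weak limits, so $X_s$ has a density and $\int b^k(s,X_s)\,ds\to\int b(s,X_s)\,ds$. Since each $b^k$ is continuous in space, the drift terms converge in this case too. Thus $(X,B)$ is a weak solution. \qed

\section{Proof of Theorem \ref{t2}}\label{s6}

No truncation is needed here, and we take $L=\infty$. Fix $\eta'\in(\frac12-\frac1{2H},\eta)$. Then
\be\label{exps}
1+H\eta'>\kappa>H,\qquad\kappa+H(\eta'-1)>0,\qquad H(1-2\eta')<1.
\ee
Choose $\vartheta\in(-\eta',1)$ with $H(1+\vartheta-\eta')<1$. We have $\sup_{n,t}\|b^n_t\|_{\eta'}\leq C$ and
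$$
\epsilon_n:=\sup_t\|b_t-b^n_t\|_{\eta'}\to0.
$$

We use two standard facts about Besov spaces \cite[Chapter~2]{BCD}. The first is the product estimate $\|g_1g_2\|_{\eta'}\leq C\|g_1\|_{\eta'}\|g_2\|_\vartheta$. The second is the smoothing property of the heat semigroup. If $I\subset[s,r]$ and $|I|\geq(r-s)/4$, then integrating out $\xi_I$ in $g(\cdot+B_r-B_s)$ replaces $g$ by its convolution $\bar g$ with the Gaussian density of covariance $c_H^2|I|^{2H}\mathrm{Id}$. With $\ell=r-s$,
\be\label{heat}
\|\bar g\|_\infty+\ell^H\|\nabla\bar g\|_\infty+\ell^{H(1+\vartheta)}\|\bar g\|_{1+\vartheta}\leq C\ell^{H\eta'}\|g\|_{\eta'}.
\ee

\subsection{Averaging bounds and existence}

\begin{lem}\label{lK}
Let $X=x+\psi+B$ be non-anticipating, with $[\psi]<\infty$.
\begin{itemize}
\item[(a)] Let $s<r$ belong to one cell. Let $g$ be a continuous random function, bounded by a constant, which is a functional of $(R,\xi)$ not depending on $\xi_I$ for $I\subset[s,r]$. If $\|g\|_{\eta'}\leq1$, then
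$$
\big\|\E[g(X_r)\,|\,\G_s]\big\|_{L^2}\leq C(1+[\psi])(r-s)^{H\eta'}.
$$
\item[(b)] Let $g_r(z)$ be deterministic, bounded, Borel and continuous in $z$. Then
$$
\Big\|\int_s^tg_r(X_r)\,dr\Big\|_{L^2}\leq C(1+[\psi])(t-s)^{1+H\eta'}\sup_r\|g_r\|_{\eta'}.
$$
\end{itemize}
In both bounds $[\psi]$ may be computed on the interval under consideration.
\end{lem}

\begin{proof}
(a) Put $r_k=r-2^{-k}(r-s)$, and write
$$
g(X_r)=g(x+\psi_s+B_r)+\sum_{k\geq0}\Big(g(x+\psi_{r_{k+1}}+B_r)-g(x+\psi_{r_k}+B_r)\Big).
$$
The partial sums are bounded. In the first term we integrate out an innovation with $I\subset[s,r]$, and in the $k$-th summand one with $I\subset[r_{k+1},r]$, each of comparable length. This is allowed by \eqref{free}, because $\psi_u$ is $\G_u$-measurable. By \eqref{heat}, the norm to be estimated is at most
$$
C(r-s)^{H\eta'}+C[\psi]\sum_{k\geq0}\big(2^{-k}(r-s)\big)^{\kappa+H(\eta'-1)}.
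$$
The claim follows from \eqref{exps}.

(b) Take $j=0$, and assume $\sup_r\|g_r\|_{\eta'}\leq1$. Divide $[s,t]$ into $2^k$ equal intervals $[u,v]$, and put
$$
J_k=\sum_{[u,v]}\E\Big[\int_u^vg_r(X_r)\,dr\,\Big|\,\G_u\Big].
$$
The difference between the integral and $J_k$ is a sum of $2^k$ martingale differences of size $O(2^{-k})$, so it tends to $0$ in $L^2$. The difference $J_{k+1}-J_k$ is also a sum of $2^k$ martingale differences. By (a),
$$
\|J_0\|_{L^2}\leq C(1+[\psi])(t-s)^{1+H\eta'},\qquad\|J_{k+1}-J_k\|_{L^2}\leq C(1+[\psi])\,2^{k/2}\big(2^{-k}(t-s)\big)^{1+H\eta'}.
$$
These bounds are summable, since $1+H\eta'>1/2$.
\end{proof}

Let $X^n=x+\psi^n+B$ solve the equation with drift $b^n$. On any interval of length $\tau$, Lemma \ref{lK}(b) gives
$$
[\psi^n]\leq C\tau^{1+H\eta'-\kappa}(1+[\psi^n]).
$$
Taking $\tau$ small and patching the intervals, we get $\sup_n[\psi^n]<\infty$ on $[0,1]$. Since $2\kappa>1$, the pairs $(X^n,B)$ are tight by Kolmogorov's criterion.

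A limit point $X=x+\psi+B$ is non-anticipating, as in Section \ref{s53}, and $[\psi]<\infty$. By Lemma \ref{lK}(b),
$$
\Big\|\psi^n_t-\int_0^tb^k_r(X^n_r)\,dr\Big\|_{L^2}\leq C(\epsilon_n+\epsilon_k).
$$
Letting $n\to\infty$ and then $k\to\infty$, we see that $(X,B)$ is a regularized solution.

\subsection{The averaged flow and uniqueness}

Fix a cell $[t_0,t_1]$, $f\in C_b^\infty$ and $n$. Let $\wt X^{t,z}$ be the flow with drift $b^n$, and put
$$
\Phi_t(z)=f\big(\wt X^{t,z}_{t_1}\big),\qquad U_t=\E_t\Phi_t.
$$
The properties \eqref{nomemory} and \eqref{dpp} hold as before. The function $W_t(y)=\Phi_t(y+B_t)$ solves the transport equation
\be\label{transport}
\partial_tW_t(y)+b^n_t(y+B_t)\cdot\nabla W_t(y)=0
\ee
in the integrated sense. Its derivatives in $y$ are bounded, and Lipschitz in $t$, with non-random constants $C_n$ depending on $n$ and $f$.

\emph{Step 1: a uniform bound.} We integrate \eqref{transport} over $[t,t_1]$ and apply $\E_t=\E_t\E_r$:
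$$
U_t(z)=\E_tf(z+B_{t_1}-B_t)+\int_t^{t_1}\E_t\big[(b^n_r\cdot\nabla U_r)(z+B_r-B_t)\big]\,dr.
$$
Put $\Lambda=\sup_t\operatorname{ess\,sup}\|U_t\|_{1+\vartheta}<\infty$. By \eqref{nomemory}, we may apply \eqref{heat} to $g=b^n_r\cdot\nabla U_r$ with some $I\subset[t,r]$. Together with the product estimate this gives
$$
\Lambda\leq\|f\|_{1+\vartheta}+C\Lambda\int_0^{2^{-j}}u^{-H(1+\vartheta-\eta')}\,du.
$$
Hence $\Lambda\leq2\|f\|_{1+\vartheta}$ for all large $j$, uniformly in $n$.

\emph{Step 2: a chain rule.} Let $X=x+\psi+B$ be a regularized solution, and put $\phi^k_t=\int_0^tb^k_r(X_r)\,dr$. Lemma \ref{lK}(b) and Fatou's lemma give
\be\label{psik}
[\psi-\phi^k]\leq C(1+[\psi])\,\epsilon_k.
\ee
The process $Y_r=\nabla\Phi_r(X_r)=\nabla W_r(x+\psi_r)$ is bounded, and $[Y]<\infty$. Let $\phi$ be any process with $[\phi]<\infty$. By the Cauchy--Schwarz inequality, the left-point Riemann sums for $\int_{t_0}^{t_1}Y\cdot d\phi$ over two successive dyadic partitions differ in $L^1$ by at most $C[Y][\phi]\,2^{-i(2\kappa-1)}$, where $2^i$ is the number of intervals. So the integral is defined as an $L^1$-limit, and
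\be\label{youngL1}
\Big\|\int_{t_0}^{t_1}Y\cdot d\phi\Big\|_{L^1}\leq C\big(\|Y\|_\infty+[Y]\big)[\phi].
\ee
By Taylor's formula and \eqref{transport}, for $u<v$ the expression
$$
W_v(x+\psi_v)-W_u(x+\psi_u)-Y_u\cdot\big((\psi-\phi^n)_v-(\psi-\phi^n)_u\big)
$$
has $L^1$-norm at most $C_n(1+[\psi])^2(v-u)^{2\kappa}$. Summing over partitions, and then using \eqref{psik} and \eqref{youngL1}, we obtain
\be\label{chain}
f(X_{t_1})-\Phi_{t_0}(X_{t_0})=\int_{t_0}^{t_1}Y\cdot d(\psi-\phi^n)=\lim_{k\to\infty}\int_{t_0}^{t_1}\big(\nabla\Phi_r\cdot(b^k_r-b^n_r)\big)(X_r)\,dr,
\ee
with the limit in $L^1$.

\emph{Step 3: conclusion.} Take the conditional expectation of \eqref{chain} given $\G_{t_0}$. By \eqref{subst}, we may replace $\Phi_{t_0}$ by $U_{t_0}$ and $\nabla\Phi_r$ by $\nabla U_r$. By \eqref{nomemory}, Lemma \ref{lK}(a) applies to $g=\nabla U_r\cdot(b^k_r-b^n_r)$, and by Step 1
$$
\|g\|_{\eta'}\leq C\|f\|_{1+\vartheta}(\epsilon_k+\epsilon_n).
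$$
Since $H\eta'>-1$, we get
$$
\E\Big|\E[f(X_{t_1})\,|\,\G_{t_0}]-U_{t_0}(X_{t_0})\Big|\leq C(1+[\psi])\,\|f\|_{1+\vartheta}\,\epsilon_n.
$$
For any two regularized solutions this gives \eqref{approx} once $n$ is large. Lemma \ref{lR} completes the proof. \qed

\section{Proof of Theorem \ref{t3}}\label{s7}

Choose $\mu\in[0,1)$ such that $t^{-\mu}\in L^q(0,1)$ and $\nu:=(1-\mu)/(1-\eta)<H$. This is possible because $\eta<1-1/(Hq')$. Put
$$
b(t,y)=t^{-\mu}\operatorname{sgn}(y)\,(|y|\wedge1)^\eta,\qquad(\mathcal TY)_t=\int_0^tb(s,Y_s)\,ds+B_t.
$$
The map $\mathcal T$ preserves the pointwise order, and $\mathcal TY\leq Y^0:=B+\int_0^\cdot s^{-\mu}\,ds$ for every $Y$. Thus $\mathcal T^kY^0$ decreases to a solution $X^+=G(B)$, which is adapted to $(\mathcal B_t)$.

Take $a\in(0,1)$ with $a^\eta/\nu\geq2a$, and put $\underline Y_t=at^\nu$. Since $\nu<H$, a.s.\ there is $\tau>0$ such that $|B_t|\leq at^\nu$ on $[0,\tau]$. On this interval
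$$
(\mathcal T\underline Y)_t=\frac{a^\eta}{\nu}\,t^\nu+B_t\geq\underline Y_t.
$$
Hence $\underline Y\leq Y^0$, and by induction $\underline Y\leq\mathcal T^kY^0$ on $[0,\tau]$. So $X^+_t\geq at^\nu$ for all small $t$.

Since $b$ is odd in $y$, $X^-=-G(-B)$ is also an adapted solution, and $X^-_t\leq-at^\nu$ for all small $t$. The laws of $X^+$ and $X^-$ are therefore mutually singular. \qed

\appendix
\section{Appendix}

\subsection{Proof of \eqref{CM}}\label{sA1}

Let $g$ vanish on $(-\infty,0]$, with $g'\in C_0^\infty(0,1)$. For $H\in(0,1)$ one component of $B^H$ has the spectral representation
$$
B^H_t=\mathrm{const}\int_\R\frac{e^{i\omega t}-1}{i\omega}\,|\omega|^{1/2-H}\,\widehat W(d\omega),
$$
with a white noise $\widehat W$. Also $g(t)=\frac1{2\pi}\int\frac{e^{i\omega t}-1}{i\omega}\,\widehat{g'}(\omega)\,d\omega$. Hence $g\in\mathcal H$ and
\be\label{CMnorm}
\|g\|_{\mathcal H}\leq C\,\big\||\omega|^{s}\,\widehat{g'}\big\|_{L^2},\qquad s=H-\tfrac12.
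\ee
For $H>1$ we apply this to the derivative of $g$ of order $\lfloor H\rfloor$ and the index $H-\lfloor H\rfloor$. This gives \eqref{CMnorm} again.

Now let $g=\sum_Iu_IS_I$. Write $g'=\sum_{i\geq0}g_i$, where $g_i$ collects the intervals with $|I|=2^{-i}$, and put $A_i^2=\sum_{|I|=2^{-i}}u_I^2$. The summands of $g_i$ have disjoint supports, so for every integer $k\geq0$
$$
\|g_i^{(k)}\|_{L^2}\leq C_k\,c_H\,2^{i(k-s)}A_i.
$$
We use this with $k=0$ and with a fixed $k>s$. For $l\in\mathbb Z$, the $L^2$-norm of $|\omega|^s\widehat{g_i}$ on $\{2^l\leq|\omega|<2^{l+1}\}$ is at most
$$
Cc_H\min\big\{2^{(l-i)s},\,2^{-(l-i)(k-s)}\big\}A_i.
$$
Since $s>0$, the minimum is summable in $l-i$. Young's convolution inequality gives $\|g\|_{\mathcal H}^2\leq Cc_H^2\sum_iA_i^2$, and it remains to take $c_H$ small. \qed

\subsection{Proofs of \eqref{var}, \eqref{young} and \eqref{flow}}\label{sA2}

The $p/\zeta$-variation of $\sigma(Y)$ is at most $C|Y|_p^\zeta$, and $\zeta/p+1/p=\bar h(1+\zeta)>1$. Thus \eqref{young} is the Young--Lo\`eve inequality \cite[Chapter~6]{FV}. Applying it on subintervals of $[t,s]$, we get
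$$
|Y|_{p;[t,s]}\leq\beta_{t,s}+CK\ell^{\bar h}\big(1+|Y|_{p;[t,s]}^\zeta\big).
$$
Since $\zeta<1$ and the left-hand side is finite, \eqref{var} follows.

For a regular pair, the drift is bounded and Lipschitz in space, and $\wt\sigma\in C_b^2$. Existence and uniqueness follow from the usual contraction argument for Young equations. For two solutions $Y,Y'$,
$$
|\wt\sigma(Y)-\wt\sigma(Y')|_p\leq\wt C\Big(|Y-Y'|_p+\|Y-Y'\|_\infty\big(|Y|_p+|Y'|_p\big)\Big).
$$
Consider an interval of length $\tau$ such that $K\tau^{\bar h}$ is below a small constant depending on the pair. On it $|Y|_p,|Y'|_p\leq1$. By the Young--Lo\`eve inequality, $\|Y-Y'\|_\infty+|Y-Y'|_p$ is then at most twice the initial distance. The interval $[t,s]$ is covered by $\wt CK^p$ such intervals, which gives \eqref{flow}. \qed

\subsection{Densities in the case $\eta=0$}

\begin{lem}\label{lD}
Let $\mathbf H^{drift}$ with $\eta=0$ and $\mathbf H^\sigma$ hold, and put $\delta'=\delta/(2H+\delta)$. Let $\pi_t$ be the law of a weak solution at time $t>0$. Then $\pi_t$ has a density, and
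$$
\|\pi_t-\pi_t*\rho_r\|_{TV}\leq Cr^{\delta'},\qquad r\leq t^{H+\delta/2}.
$$
\end{lem}

\begin{proof}
Here $H<1$ and $1/q'\geq H+\delta$. Take $L=\infty$ and $j=0$. Put $\ell=r^{1/(H+\delta/2)}\leq t$ and
$$
\widehat X=X_{t-\ell}+\sigma(X_{t-\ell})(B_t-B_{t-\ell}).
$$
By \eqref{var} and \eqref{young}, $\E|X_t-\widehat X|\leq C\ell^{H+\delta}$.

Choose $I\subset[t-\ell,t]$ with $|I|\geq\ell/4$, and condition on $\G_{t-\ell}$ and on all innovations except $\xi_I$. By \eqref{free}, the law $\widehat\pi$ of $\widehat X$ is a mixture of Gaussian laws with covariances at least $C^{-1}\ell^{2H}\mathrm{Id}$. Therefore $\|\widehat\pi*(\rho_r-\rho_{r/2})\|_{L^1}\leq Cr\ell^{-H}$. Also $\|\nabla(\rho_r-\rho_{r/2})\|_{L^1}\leq C/r$. Hence
$$
\|\pi_t*(\rho_r-\rho_{r/2})\|_{L^1}\leq C\Big(\frac{\ell^{H+\delta}}{r}+\frac r{\ell^{H}}\Big)=2Cr^{\delta'}.
$$
Summing over $r,r/2,r/4,\dots$, we see that $\pi_t*\rho_{2^{-k}r}$ converges in $L^1$. The limit is the density of $\pi_t$, and the stated bound follows.
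\end{proof}

\end{document}
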